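\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
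\DeclareMathOperator{\GL}{GL}

\title{Rademacher's problem for non-linear monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Gonality, Hurwitz curve, noncongruence subgroup, character variety,
Markoff surface, modular group}
\subjclass[2020]{Primary: 14H30; Secondary: 11G18, 14H51, 20H10}

\begin{document}

\begin{abstract}
We consider the coverings of a fixed complex curve whose monodromy is given by
rational maps of bounded degree over an arbitrary field. We show that such a
covering has large genus and large gonality unless, after a base change of
bounded degree, it has an abelian component with two generators. This applies to
the Hurwitz curves of all finite simple groups of Lie type of bounded rank. For
$\SL_2$ there are no exceptions, and the gonality is bounded from below by a power
of the degree. In particular, the moduli curves of elliptic curves with an
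$\SL_2(\F_q)$- or $\PSL_2(\F_q)$-structure, over all $q$, have only finitely many
components of any given genus or gonality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Rademacher conjectured, and Dennin~\cite{Dennin} proved, that there are only
finitely many congruence modular curves of a given genus. By the work of
Zograf~\cite{Zograf} and Abramovich~\cite{Abramovich}, both the genus and the
gonality of these curves grow linearly with the degree. Nothing of the kind holds
for arbitrary subgroups of the modular group, and one would like to know which
families of noncongruence curves retain this finiteness property.

Natural candidates are the Hurwitz curves. For a finite group~$G$, let $M(G)$ be
the moduli curve of elliptic curves with a $G$-structure, i.e., with a Galois
covering with group~$G$ branched over the origin only, see~\cite{Chen18,Chen25}.
Abelian groups give congruence curves, and the first simple groups to look at
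are $\PSL_2(\F_q)$. Chen~\cite{Chen24} proved an analogue of Rademacher's
conjecture for one series of components $M_p\subset M(\SL_2(\F_p))$, with $p$
prime and the commutator of trace~$-2$. His proof rests on the transitivity of
the modular action on the Markoff triples modulo a large prime,
see~\cite{BGS,Chen24}, which makes an exact count of the ramification possible.
This leaves the problem open for the other components, for non-prime fields, and
for groups of higher rank. It also leaves open the growth of the gonality, which
controls the points of bounded degree. Related results on the non-planarity of
the Markoff graphs are found in~\cite{dCI,SY}.

For \emph{linear} monodromy modulo a prime, the growth of the genus is studied
by Cadoret and Tamagawa~\cite{CT}, and that of the gonality by Ellenberg, Hall,
and Kowalski~\cite{EHK}. The latter authors need the first eigenvalue of the
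Schreier graph to decay at most polylogarithmically, and they obtain this from
the growth theorems for linear groups. The monodromy of a Hurwitz curve acts on a
character variety and is not linear. To my knowledge, no such spectral estimate
is available even for the Markoff graphs. In this paper we prove the growth of
both invariants for all algebraic actions, using neither a spectral gap nor a
description of the orbits. (Another non-linear family, that of dynatomic curves,
is treated by entirely different methods in~\cite{JX}.)

\subsection{The subject}
Fix a smooth connected complex algebraic curve~$U$, let $\Gamma=\pi_1(U)$, and
fix a nonempty finite generating set $S=S^{-1}$ of~$\Gamma$. A finite transitive
$\Gamma$-set~$O$ defines a connected unramified covering $U_O\to U$ of
degree~$|O|$. We denote by~$C_O$ its smooth projective model, by $g(C_O)$ the
genus, and by $\gon C_O$ the \emph{gonality}, i.e., the least degree of a
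nonconstant map $C_O\to\PP^1$.

\begin{definition}
The set $O$ has \emph{complexity at most~$D$} if there are an algebraically
closed field~$\Bbbk$ and an injection $O\subset\PP^D(\Bbbk)$ such that each
$s\in S$ acts on~$O$ by a collection of $D+1$ forms of the same degree $\le D$
with no common zero in~$O$.
\end{definition}

The field, its characteristic, and the coefficients of the forms may all depend
on~$O$.

\begin{definition}
The set $O$ is \emph{$J$-elementary} if there are a subgroup
$\Gamma'\subset\Gamma$ of index at most~$J$ and a $\Gamma'$-orbit in~$O$ on which
$\Gamma'$ acts through an abelian group with at most two generators.
\end{definition}

If $O$ is $J$-elementary, the normal core of~$\Gamma'$ acts through an abelian
group on each of its orbits. Hence, the monodromy group of $U_O\to U$ has an
abelian normal subgroup of index at most~$J!$.

\begin{convention}
All constants may depend on~$U$ and~$S$. We use without further reference the
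inequalities $\gon C\le\gon C'\le e\gon C$ for a map $C'\to C$ of
degree $e\ge1$, see~\cite[Proposition A.1]{Poonen}.
\end{convention}

\subsection{Principal results}
The first two statements concern arbitrary algebraic actions.

\begin{theorem}\label{th.genus}
For each $D$, there are $\epsilon>0$ and $J$ with the following property. If $O$
has complexity at most~$D$ and $g(C_O)\le\epsilon|O|$, then $O$ is $J$-elementary
and $g(C_O)\le1$.
\end{theorem}

\begin{theorem}\label{th.gon}
For each pair $D$, $d$, there is $J$ with the following property. If $O$ has
complexity at most~$D$ and $\gon C_O\le d$, then $O$ is $J$-elementary.
\end{theorem}

Let now $\pi$ be a finitely generated group, and fix a homomorphism
$\Gamma\to\Out\pi$. The principal example is the monodromy of a family of
punctured curves over~$U$. An epimorphism $\varphi\colon\pi\to G$ onto a finite
group gives rise to two finite $\Gamma$-sets: the orbit $O_{\rm in}$ of its
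conjugacy class and the orbit $O_{\rm abs}$ of its kernel. The corresponding
curves are the \emph{inner} and \emph{absolute Hurwitz curves} of~$\varphi$.
Taking for the family the Legendre curve minus the origin, or the sphere with
four punctures, one obtains, up to a base change of bounded degree, the components
of $M(G)$, or those of the Hurwitz spaces with four branch points.

\begin{addendum}\label{add.Hurwitz}
Fix $\Gamma\to\Out\pi$ and an integer~$r$. The finite $\Gamma$-orbits of
isomorphism classes of semisimple representations $\pi\to\GL_r(\Bbbk)$, over all
algebraically closed fields~$\Bbbk$, have bounded complexity. Consequently, for
each~$d$ there is~$J$ with the following property. If $G$ has a faithful
semisimple representation of dimension~$r$ over some~$\Bbbk$ and
$\gon C_{O_{\rm in}}\le d$, then $O_{\rm abs}$ is $J$-elementary.
\end{addendum}

In rank two, one can say much more. For $\theta\in\Bbbk^4$, consider the affine
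cubic surface
\begin{equation}\label{eq.cubic}
X_\theta\colon\quad x^2+y^2+z^2+xyz=\theta_xx+\theta_yy+\theta_zz+\theta_0.
\end{equation}
These surfaces include the relative $\SL_2$-character varieties of the torus with
one puncture and the sphere with four punctures, see~\cite{CL}. The group
$W=\langle s_x,s_y,s_z\mid s_x^2=s_y^2=s_z^2=1\rangle$ acts on~$X_\theta$. The
involution $s_x$ replaces $x$ with $\theta_x-yz-x$ and retains $y$ and~$z$, and
$s_y$, $s_z$ are similar. The subgroup $W^+$ of even words is freely generated
by $s_zs_y$ and $s_zs_x$. We identify it with
$\Gamma(2)/\!\pm1=\pi_1(\PP^1\smallsetminus\{0,1,\infty\})$ as in
Subsection~\ref{s.traces}.

\begin{theorem}\label{th.cubic}
There is an absolute constant $c>0$ such that, for any field~$\Bbbk$, any
$\theta\in\Bbbk^4$, and any finite $W^+$-orbit $O\subset X_\theta(\Bbbk)$, one has
\[
\gon C_O\ge c\,|O|^{0.46},\qquad g(C_O)\ge c\,|O|-1.
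\]
\end{theorem}

\begin{theorem}\label{th.MG}
For each $d$, there is $q_0$ such that, for every prime power $q>q_0$ and
$G=\SL_2(\F_q)$ or $\PSL_2(\F_q)$, all components of $M(G)_{\CC}$ have gonality
greater than~$d$. Hence, these curves have altogether only finitely many
components of any given gonality or genus.
\end{theorem}

\begin{corollary}\label{cor.points}
For each $d$, all sufficiently large $q$, and $G$ as above, the curve $M(G)$ has
only finitely many points of degree at most~$d$ over~$\Q$.
\end{corollary}

Theorems~\ref{th.genus} and~\ref{th.gon} and Addendum~\ref{add.Hurwitz} are
proved in Section~\ref{S.general}, Theorem~\ref{th.cubic} in
Section~\ref{S.cubic}, and the last two statements in Section~\ref{S.MG}.

\subsection{Ramifications and open questions}
The elementary coverings cannot be excluded from the general theorems, nor can
the number of generators be lowered. Indeed, the multiplication by a prime~$p$ on
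an elliptic curve corresponds to the action of~$\Z^2$ on $\F_p^2$ by translations,
which has complexity at most~$2$. The curves $y^n=f(x)$, with $f$ fixed and square
free of degree at least~$3$, correspond to actions on the $n$-th roots of unity.
They have bounded gonality and genus linear in~$n$; thus, one cannot assert in
Theorem~\ref{th.gon} that the genus is small.

For Chen's curves~$M_p$, the orbit has size of order~$p^2$, see~\cite{Chen24}, and
Theorem~\ref{th.cubic} gives $\gon M_p\ge c\,p^{0.92}$. By~\cite{EHK}, the
conjectural expansion of the Markoff graphs would raise the exponent to~$2$.

In higher rank, small orbits exist for infinitely many simple groups: Chen,
Lubotzky, and Tiep~\cite{CLT} found infinitely many groups $\PSL_3(\F_q)$ that are
characteristic quotients of the free group~$F_2$, so that $|O_{\rm abs}|=1$.
I do not know whether, for simple groups of bounded rank and fixed~$J$, the
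$J$-elementary absolute orbits of the modular group have bounded size. Besides,
our proofs of Theorems~\ref{th.genus} and~\ref{th.gon} give no explicit values
of~$\epsilon$ or~$J$.

\subsection{Idea of the proof}
In Section~\ref{S.limit}, we show that a sequence of coverings of bounded
complexity is asymptotically Galois over a fixed finite covering of~$U$: each loop
either acts trivially or fixes a vanishing proportion of the fibre. The argument
uses the counting measure on an ultraproduct, a device from model theory,
cf.~\cite{HW}. Once this is known, small genus leaves, by the Riemann--Hurwitz
formula, only spherical and Euclidean orbifolds.

In Section~\ref{S.spectrum}, we use Korevaar's method~\cite{Korevaar,GNY} to show
that a covering of small gonality has \emph{many} small eigenvalues. Unlike the
first eigenvalue alone, used in~\cite{Zograf,Abramovich,EHK}, these are detected
by the fixed points of short words. For bounded gonality, the random walk on the
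limit graph turns out to be recurrent, and we conclude by Varopoulos' theorem.
(For limits of planar graphs, recurrence is a theorem of Benjamini and
Schramm~\cite{BS}; for a spectral approach, see~\cite{Lee}.)

On the cubic surfaces, the fixed points can be counted for words of logarithmic
length. Theorem~\ref{th.cubic} then follows from a trace estimate in the manner
of Sarnak and Xue~\cite{SX}; for the Markoff graphs, traces of this kind were
studied in~\cite{dCIM}.

\section{Limits of algebraic actions}\label{S.limit}

This section is purely algebraic. We only use the fact that $\Gamma$ is finitely
generated.

\subsection{Settings}
Fix a non-principal ultrafilter~$\omega$ on the positive integers. The words
`almost all' and the symbol $\lim$ refer to~$\omega$. For a permutation~$\gamma$
of a finite set~$P$, we denote by $\fix(\gamma,P)$ the proportion of the points
of~$P$ fixed by~$\gamma$.

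Let $O_i\subset\PP^D(\Bbbk_i)$ be a sequence of finite transitive $\Gamma$-sets
of complexity at most~$D$. Consider the ultraproducts
\[
\K=\prod\Bbbk_i/\omega,\qquad O_\omega=\prod O_i/\omega\subset\PP^D(\K).
\]
A subset $Z\subset O_\omega$ is \emph{internal} if it is the ultraproduct of some
subsets $Z_i\subset O_i$; we then let $\mu(Z)=\lim|Z_i|/|O_i|$. The
group~$\Gamma$ acts on~$O_\omega$, and $\mu$ is an invariant finitely additive
probability measure on the internal sets.

We equip $O_\omega$ with the topology induced by the Zariski topology of
$\PP^D(\K)$. It is Noetherian. Closed sets are given by finitely many equations;
hence, they are internal.

\subsection{The limit space}

\begin{lemma}\label{lem.space}
The group $\Gamma$ acts on $O_\omega$ by homeomorphisms, and the fixed point set
of each $\gamma\in\Gamma$ is closed. The only nonempty closed invariant subset
is~$O_\omega$ itself.
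\end{lemma}

\begin{proof}
Since the degrees are bounded, each $s\in S$ acts on~$O_\omega$ by a collection
of forms over~$\K$ with no common zero in~$O_\omega$. Composing, we get such a
collection $(f_0,\ldots,f_D)$ for each $\gamma\in\Gamma$. Hence, $\gamma$ is
continuous, and its fixed points are given by the equations
$x_af_b(x)=x_bf_a(x)$.

Let $Z=\prod Z_i/\omega$ be nonempty and invariant. As $S$ is finite, for almost
all~$i$ the set $Z_i$ is nonempty and invariant under all of~$S$. By
transitivity, $Z_i=O_i$.
\end{proof}

\begin{lemma}\label{lem.null}
The irreducible components of $O_\omega$ are pairwise disjoint, and $\Gamma$
permutes them transitively. Any proper closed subset of a component has measure
zero.
\end{lemma}

\begin{proof}
There are finitely many components. The set of the points lying in more than one
of them is closed and invariant, and it contains no component. By
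Lemma~\ref{lem.space}, it is empty. The union of the translates of one component
is closed, invariant, and nonempty; hence, it is~$O_\omega$.

Assume that a component~$P$ has a proper closed subset of positive measure, and
choose a minimal such subset~$Z$. Then $Z$ and all its translates are minimal
among the closed sets of positive measure. Therefore, two distinct translates
meet in a set of measure zero, and there are at most $1/\mu(Z)$ of them. Their
union is closed and invariant, so it equals~$O_\omega$. Being irreducible, $P$
lies in a single translate: $P\subset\gamma Z\subsetneq\gamma P$. This
contradicts the maximality of a component.
\end{proof}

\subsection{The limit group}
Pick a component $P=\prod P_i/\omega$. Let $\Delta\subset\Gamma$ be its
stabilizer, and let $N\subset\Delta$ be the kernel of the action on~$P$. The
index $m=[\Gamma:\Delta]$ is finite, so that $\Delta$ is finitely generated. Fix
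representatives $\gamma_1=1,\gamma_2,\ldots,\gamma_m$ of $\Gamma/\Delta$. We call
$Q=\Delta/N$ the \emph{limit group} of the sequence.

\begin{proposition}\label{prop.limit}
One has:
\begin{enumerate}
\item for almost all $i$, the set $P_i$ is a $\Delta$-orbit and $O_i$ is the
disjoint union of the sets $\gamma_jP_i$;
\item each $\gamma\in N$ acts trivially on almost all $P_i$;
\item $\lim\fix(\gamma,P_i)=0$ for each $\gamma\in\Delta\smallsetminus N$.
\end{enumerate}
\end{proposition}

\begin{proof}
The invariance of~$P$ under the generators of~$\Delta$ and the decomposition
$O_\omega=\bigsqcup\gamma_jP$ are finitely many conditions; hence, they hold for
almost all~$i$. For such~$i$, an element of~$\Gamma$ taking a point of~$P_i$ to a
point of~$P_i$ lies in~$\Delta$, and the transitivity of~$\Delta$ on~$P_i$ follows
from that of~$\Gamma$ on~$O_i$. Statement~(2) is the definition of~$N$.
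Statement~(3) is Lemma~\ref{lem.null} applied to the fixed point set of~$\gamma$
in~$P$.
\end{proof}

\begin{corollary}\label{cor.elementary}
Assume that $Q$ has an abelian subgroup of finite index with at most two
generators. Then there is $J$ such that almost all $O_i$ are $J$-elementary.
\end{corollary}

\begin{proof}
Let $\Gamma'\subset\Delta$ be the preimage of this subgroup, and let
$J=[\Gamma:\Gamma']$. Since $\Gamma'$ is finitely generated and $\Gamma'/N$ is
finitely presented, $N$ is the normal closure in~$\Gamma'$ of a finite set. By
Proposition~\ref{prop.limit}(2), for almost all~$i$ the whole group~$N$ acts
trivially on~$P_i$. Then any $\Gamma'$-orbit in~$P_i$ is as required.
\end{proof}

\section{Gonality and small eigenvalues}\label{S.spectrum}

Here, $O$ is any finite transitive $\Gamma$-set, with no restriction on its
complexity. Let $n=|O|$. We consider the operator $L=\sum_{s\in S}(1-s)$ on the
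space~$\R^O$ with its standard inner product. It is symmetric, with spectrum in
$[0,2|S|]$, and
\[
\langle Lh,h\rangle=\frac12\sum_{s\in S}\sum_{x\in O}(h(sx)-h(x))^2.
\]

\subsection{Averaging}
Let $\tilde U$ be the universal covering of~$U$, with a $\Gamma$-invariant
conformal metric. Then $U_O=\Gamma\backslash(\tilde U\times O)$, and each $x\in O$
defines a map $p_x\colon\tilde U\to U_O$, so that $p_{\gamma x}\circ\gamma=p_x$.
Fix a closed disk $B\subset\tilde U$ projecting injectively to~$U$. Let $\sigma$
be the measure on~$C_O$ that is the sum of the normalized area measures of the
disks $p_x(B)$; its total mass is~$n$.

For a Lipschitz function~$f$ on~$C_O$, denote by $\bar f(x)$ its mean value on
$p_x(B)$, and by $E(f)=\int|\nabla f|^2$ its Dirichlet integral. The latter
depends on the conformal structure only.

\begin{lemma}\label{lem.average}
There is a constant $b>0$, independent of $O$ and $f$, such that
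\[
\int f^2\,d\sigma\le\|\bar f\|^2+bE(f),\qquad
\langle L\bar f,\bar f\rangle\le bE(f).
\]
\end{lemma}

\begin{proof}
Choose a connected relatively compact domain $\Omega\subset\tilde U$ with smooth
boundary containing~$B$ and all $s^{-1}B$, $s\in S$. The numbers $\bar f(x)$ and
$\bar f(sx)$ are the mean values of $f\circ p_x$ on~$B$ and $s^{-1}B$,
respectively. By the Poincar\'e inequality on~$\Omega$, both the variance of
$f\circ p_x$ on~$B$ and $(\bar f(sx)-\bar f(x))^2$ are bounded by a constant times
$\int_\Omega|\nabla(f\circ p_x)|^2$. Now sum over~$x$. The fibres of
$\Omega\times O\to U_O$ have the same cardinalities as those of $\Omega\to U$,
which are bounded. Hence, the sum of these integrals is at most a constant
times~$E(f)$.
\end{proof}

\subsection{Test functions}
An \emph{annulus} is a set $A=\{z\in\CC\mid r\le|z-z_0|<R\}$, where
$0\le r<R<\infty$; we let $2A=\{z\mid r/2\le|z-z_0|<2R\}$. We need the following
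special case of \cite[Theorem 1.1]{GNY}, which refines a construction
of~\cite{Korevaar}.

\begin{theorem}[Grigor'yan--Netrusov--Yau]\label{th.GNY}
There is an absolute constant $c_0>0$ with the following property. For any finite
non-atomic Borel measure~$\nu$ on~$\CC$ and any integer $k\ge1$, there are annuli
$A_1,\ldots,A_k$ such that $\nu(A_j)\ge c_0\nu(\CC)/k$ and the annuli $2A_j$ are
pairwise disjoint.
\end{theorem}

\begin{proposition}\label{prop.spectrum}
There is a constant $c_1>0$ such that, if $\gon C_O\le d$ and $0<\eta\le1$, the
operator~$L$ has at least $c_1\eta n/d$ eigenvalues in $[0,\eta]$, counted with
multiplicities.
\end{proposition}

\begin{proof}
Let $a=6\pi/c_0$ and $k=\lfloor\eta n/(2abd)\rfloor$. We show that there are at
least~$k$ such eigenvalues. As $0$ is always an eigenvalue, one can then take
$c_1=1/(4ab)$. Thus, assume that $k\ge1$.

Let $\psi\colon C_O\to\PP^1$ be a nonconstant map of degree at most~$d$. Apply
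Theorem~\ref{th.GNY} to the measure $\nu=\psi_*\sigma$, which is non-atomic of
mass~$n$. Let $u_j$ be the function equal to~$1$ on~$A_j$, to~$0$ outside~$2A_j$,
and linear in the radius in between. Each of the (at most two) intermediate rings
contributes $3\pi$ to its Dirichlet integral. Hence, $f_j=u_j\circ\psi$ satisfies
\[
E(f_j)\le6\pi d,\qquad\int f_j^2\,d\sigma\ge c_0n/k.
\]
The sets $\{f_j\ne0\}$ are pairwise disjoint. Therefore, for each~$f$ in the
$k$-dimensional span of the~$f_j$, one has
\[
bE(f)\le\frac{abdk}{n}\int f^2\,d\sigma\le\frac\eta2\int f^2\,d\sigma.
\]
By Lemma~\ref{lem.average}, it follows that $\int f^2\,d\sigma\le2\|\bar f\|^2$ and
$\langle L\bar f,\bar f\rangle\le\eta\|\bar f\|^2$. The first inequality shows that
$f\mapsto\bar f$ is injective on the span, and the statement follows from the
second one and the min-max principle.
\end{proof}

\section{Proof of Theorems~\ref{th.genus} and~\ref{th.gon}}\label{S.general}

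Both theorems are proved by contradiction. Given a sequence~$O_i$ of
counterexamples, we use the notation $\Delta$, $N$, $Q$, $P_i$, $\gamma_j$ of
Section~\ref{S.limit}.

\subsection{Proof of Theorem~\ref{th.genus}}
If the theorem fails, for each~$i$ there is a set~$O_i$ of complexity at most~$D$
such that $g_i:=g(C_{O_i})\le|O_i|/i$ and either $g_i\ge2$ or $O_i$ is not
$i$-elementary.

Let $U'\to U$ be the covering with $\pi_1(U')=\Delta$. Let $g'$ be its genus, let
$\delta_1,\ldots,\delta_v\in\Delta$ be loops about its punctures, and let
$e_j\le\infty$ be the order of~$\delta_j$ in~$Q$. By
Proposition~\ref{prop.limit}(1), for almost all~$i$ the curve $U_{O_i}$ is the
covering of~$U'$ defined by the $\Delta$-set~$P_i$. Thus,
\begin{equation}\label{eq.RH}
\frac{2g_i-2}{|P_i|}=2g'-2+\sum_j\Bigl(1-\frac{n_{ij}}{|P_i|}\Bigr),
\end{equation}
where $n_{ij}$ is the number of cycles of~$\delta_j$ on~$P_i$.

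By Proposition~\ref{prop.limit}(2), for almost all~$i$ these cycles have length at
most~$e_j$, so that $n_{ij}/|P_i|\ge1/e_j$. By Proposition~\ref{prop.limit}(3), for
each integer $l<e_j$ the proportion of the points lying in cycles of length at
most~$l$ tends to zero. It follows that $\lim n_{ij}/|P_i|=1/e_j$. Let
\[
\kappa=2g'-2+\sum_j(1-1/e_j).
\]
Then the right-hand side of~\eqref{eq.RH} tends to~$\kappa$ and, for almost
all~$i$, does not exceed~$\kappa$. Since $g_i/|P_i|\le m/i$, we get $\kappa\le0$,
and hence $g_i\le1$ for almost all~$i$.

The group~$Q$ is a quotient of the fundamental group of the orbifold of
genus~$g'$ with cone points (or punctures) of orders~$e_j$. This orbifold has
Euler characteristic $-\kappa\ge0$, so its group contains $\Z^r$, $r\le2$, as a
subgroup of finite index. By Corollary~\ref{cor.elementary}, almost all~$O_i$ are
$J$-elementary for one and the same~$J$. This is a contradiction.\qed

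\subsection{Proof of Theorem~\ref{th.gon}}
Assume that, for each~$i$, there is a set~$O_i$ of complexity at most~$D$ with
$\gon C_{O_i}\le d$ which is not $i$-elementary.

The element $M=1-L/(2|S|)$ of the group ring $\R[\Gamma]$ defines the lazy simple
random walk. For an integer $t\ge1$, write $M^t=\sum_\gamma\rho_t(\gamma)\gamma$;
the sum is finite. The spectrum of~$M$ on $\R^{O_i}$ lies in $[0,1]$, and an
eigenvalue of~$L$ in $[0,1/t]$ contributes at least $(1-\frac1{2t})^t\ge\frac12$
to the trace of~$M^t$. Hence, Proposition~\ref{prop.spectrum} yields
\begin{equation}\label{eq.return}
\sum_\gamma\rho_t(\gamma)\fix(\gamma,O_i)=\frac{\tr M^t}{|O_i|}\ge\frac{c_1}{2dt}.
\end{equation}
By Proposition~\ref{prop.limit},
\[
\lim\fix(\gamma,O_i)=\frac1m\,\#\{j\mid\gamma_j^{-1}\gamma\gamma_j\in N\}.
\]
Thus, the limit of the left-hand side of~\eqref{eq.return} is the average,
over~$j$, of the probability that the lazy walk on the Schreier graph $\Gamma/N$
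started at $\gamma_jN$ is back at $\gamma_jN$ at time~$t$. Since $\sum1/t$
diverges, this graph is recurrent.

The graph is connected and of bounded valency, and $Q$ acts on it by right
multiplication, freely on the vertices and with finitely many orbits. Hence, it
is quasi-isometric to a Cayley graph of~$Q$. We use two standard facts,
see~\cite[\S3]{Woess}. First, recurrence is a quasi-isometry invariant of
connected graphs of bounded valency. Second, by Varopoulos' theorem, a finitely
generated group with a recurrent Cayley graph contains $\Z^r$, $r\le2$, as a
subgroup of finite index. Now Corollary~\ref{cor.elementary} gives a
contradiction.\qed

\subsection{Proof of Addendum~\ref{add.Hurwitz}}
The scheme $\Hom(\pi,\GL_r)$ is affine and of finite type over~$\Z$. By Seshadri's
theorem~\cite[Theorem 2]{Seshadri}, the ring of its functions invariant under
conjugation is finitely generated over~$\Z$; let $t_1,\ldots,t_l$ be generators.
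This ring contains the coefficients of the characteristic polynomials of all
elements of~$\pi$. Hence, by the Brauer--Nesbitt theorem, $(t_1,\ldots,t_l)$ embeds
the set of classes of semisimple representations over any algebraically closed
field~$\Bbbk$ into~$\Bbbk^l$.

Lift each $s\in S$ to an automorphism of~$\pi$. It takes each~$t_j$ to an integral
polynomial in $t_1,\ldots,t_l$, and these polynomials do not depend on~$\Bbbk$.
Homogenizing, we obtain the bound on the complexity.

For the second statement, let $O$ be the orbit of the class of the composition
$\pi\to G\subset\GL_r(\Bbbk)$. There are surjective $\Gamma$-maps
$O_{\rm in}\to O\to O_{\rm abs}$. The first one gives $\gon C_O\le d$, so that $O$ is
$J$-elementary by Theorem~\ref{th.gon}. Then so is its quotient $O_{\rm abs}$.\qed

\section{Proof of Theorem~\ref{th.cubic}}\label{S.cubic}

We may assume that $\Bbbk$ is algebraically closed. Write $X=X_\theta$. This
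surface is irreducible: a linear factor of~\eqref{eq.cubic} would have leading
form $x$, $y$, or~$z$, whereas fixing one coordinate never makes the equation
vanish identically.

\subsection{Hyperbolic words}
We identify the elements $w\in W$ with the reduced words in $s_x$, $s_y$, $s_z$ and
denote by $|w|$ the length. An element is \emph{hyperbolic} if its cyclic
reduction contains all three letters. Over~$\CC$, the next lemma follows
from~\cite{CL}; we need it in all characteristics.

\begin{lemma}\label{lem.finite}
A hyperbolic element has finitely many fixed points in $X(\Bbbk)$.
\end{lemma}

\begin{proof}
We may assume that the element~$w$ is cyclically reduced. Suppose that it fixes an
irreducible curve pointwise, and let $F$ be the function field of this curve. We
obtain a fixed point $p_0\in X(F)$ and a valuation~$v$ of $F/\Bbbk$ at which one of
the coordinates of~$p_0$ has a pole. Applying the letters of~$w$ one by one, we get
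a periodic sequence $p_j\in X(F)$, $j\in\Z$, in which any two consecutive steps use
distinct letters.

Call $h(f)=\max(0,-v(f))$ the \emph{height} of $f\in F$, and let $H>0$ be the
largest height of a coordinate of any~$p_j$. If a step replaces $x$ with~$x'$,
then $yz=\theta_x-x-x'$, so that $v(yz)\ge-H$. The other letters are similar.
Thus,
\begin{itemize}
\item[$(*)$] if one of the two coordinates retained by a step has height~$H$, the
other one has height~$0$.
\end{itemize}

Assume that $p_j=(x,y,z)$ has a coordinate of height~$H$. At least one of the two
steps adjacent to~$p_j$ retains this coordinate. By~$(*)$, up to renaming,
$h(y)=H$ and $h(z)=0$. If $h(x)<H$, then $y^2$ is the only term of the least
valuation in~\eqref{eq.cubic}, which is impossible. Hence, the heights are
$(H,H,0)$.

By~$(*)$ again, the next step is not~$s_z$. Thus, $p_{j+1}$ has the same
coordinate~$z$ and a coordinate of height~$H$. By the previous paragraph, its
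heights are also $(H,H,0)$. By induction, the letter~$s_z$ never occurs, which is
a contradiction.
\end{proof}

\subsection{Counting fixed points}
Assign to each reduced word a triple of integers as follows. Start with
$(1,1,1)$, read the word from right to left, and let each letter replace the
corresponding entry with the sum of the other two. Denote by $e(w)$ the largest
entry of the result. For $w\ne1$, it is the entry changed last; hence, the entries
never decrease. By induction, they bound the degrees of the three polynomials
that define the action of~$w$.

For $w\ne1$ the triple is, up to order, $(a,b,a+b)$, and the two reduced extensions
of~$w$ to the left have $e=2a+b$ and $e=a+2b$. The sum of these numbers is $3e(w)$.
Therefore,
\begin{equation}\label{eq.sum}
\sum_{|w|=l}e(w)=2\cdot3^l,\qquad l\ge1.
\end{equation}

\begin{lemma}\label{lem.Bezout}
A hyperbolic element $w$ has at most $9e(w)$ fixed points in $X(\Bbbk)$.
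\end{lemma}

\begin{proof}
Let $Z\subset\PP^3\times\PP^3$ be the closure of the graph of $w\colon X\to X$,
and let $h_1$, $h_2$ be the two hyperplane classes. Both projections map~$Z$
birationally onto a cubic surface, so that $h_1^2\cdot Z=h_2^2\cdot Z=3$. A general
pair of hyperplanes, one in each factor, meets~$Z$ in a finite subset of the graph
itself. Hence, $h_1h_2\cdot Z$ is the number, with multiplicities, of the common
zeros on~$X$ of a linear polynomial and a polynomial of degree at most $e(w)$. This
number does not exceed $3e(w)$. Thus, the degree of~$Z$ in the Segre embedding is
at most $6+6e(w)\le9e(w)$.

The diagonal is a linear section of the Segre variety. By Lemma~\ref{lem.finite},
each fixed point of~$w$ is an irreducible component of the intersection of~$Z$
with the diagonal. By B\'ezout's inequality~\cite[Example 12.3.1]{Fulton}, the
number of components of a linear section of~$Z$ is at most $\deg Z$.
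\end{proof}

Let $T_l\in\R[W]$ be the sum of all words of length~$l$. Fix a finite $W^+$-orbit
$O\subset X(\Bbbk)$, and let $n=|O|$. The elements $T_{2l}$ act on~$\R^O$.

\begin{corollary}\label{cor.trace}
For $l\ge1$, one has $\tr T_{2l}\le6\cdot2^ln+18\cdot9^l$.
\end{corollary}

\begin{proof}
The trace is the sum of the numbers of fixed points in~$O$ of the words of
length~$2l$. Such a word, if not hyperbolic, has the reduced form $uvu^{-1}$, where
$v$ is a word of length $2j$ in two letters, $1\le j\le l$. There are six choices
for~$v$ and then at most $2^{l-j}$ choices for~$u$. Hence, these words contribute
at most $6\cdot2^ln$. For the others, use Lemma~\ref{lem.Bezout}
and~\eqref{eq.sum}.
\end{proof}

\subsection{End of the proof}
Take for~$S$ the set of the six words of length two. Then $L=9-T_1^2$. The
eigenvalues~$\lambda$ of $T_1^2$ on~$\R^O$ lie in $[0,9]$, as $T_1$ acts on the
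functions on $O\cup s_xO$ by a symmetric operator of norm at most~$3$.

One has $T_2=T_1^2-3$ and $T_{l+1}=T_1T_l-2T_{l-1}$ for $l\ge2$. Hence,
$T_{2l}=\tau_l(T_1^2)$ for a certain polynomial~$\tau_l$. Substituting
$\lambda=2(\xi+\xi^{-1})^2$ and solving the recursion, we find
\begin{equation}\label{eq.tau}
\tau_l(\lambda)=2^l\Bigl(\xi^{2l}+\xi^{-2l}+\frac12\sum_{|j|<l}\xi^{2j}\Bigr),
\qquad l\ge1.
\end{equation}
If $\lambda\le8$, then $|\xi|=1$ and $\tau_l(\lambda)\ge-(l+2)2^l$. If $\lambda>8$,
we can take $1<\xi\le\sqrt2$. Then all terms in~\eqref{eq.tau} are positive and
$\tau_l(\lambda)\ge\zeta^l$, where $\zeta=2\xi^2\in(2,4]$. Furthermore,
\[
9-\lambda=\frac{(4-\zeta)(\zeta-1)}{\zeta}\ge\frac{4-\zeta}2.
\]
Thus, if $l\ge2$ and $9-\lambda\le1/l$, then
$\tau_l(\lambda)\ge4^l(1-\frac1{2l})^l\ge\frac12\,4^l$.

Let $d=\gon C_O$. Combining these estimates with Proposition~\ref{prop.spectrum}
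for $\eta=1/l$ and with Corollary~\ref{cor.trace}, we obtain, for $l\ge2$,
\[
\frac{c_1n}{2dl}\,4^l-(l+2)2^ln\le\tr T_{2l}\le6\cdot2^ln+18\cdot9^l.
\]
We may assume that $n\ge21$. Let $l\ge2$ be the largest integer with
$(9/2)^l\le n$. Then $9^l\le2^ln$, and hence
\[
d\ge\frac{c_12^l}{2l(l+26)}.
\]
Since $\log2/\log(9/2)>0.46$, the bound on the gonality follows.

The elements of~$S$ have degree at most~$3$, so that $O$ has complexity at
most~$3$. By Theorem~\ref{th.genus}, either $g(C_O)>\epsilon n$ or $g(C_O)\le1$. In
the latter case $d\le2$, and $n$ is bounded by what has just been proved. This
gives the bound on the genus.\qed

\section{Proof of Theorem~\ref{th.MG}}\label{S.MG}

It remains to relate the components of $M(G)$ to the orbits on the cubic surfaces
and to show that these orbits are large.

\subsection{Trace coordinates}\label{s.traces}
Let $F_2=\langle a,b\rangle$, so that $\Out^+F_2=\SL_2(\Z)$. The components of
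$M(G)_{\CC}$ are the quotients of the upper half plane by the stabilizers
in $\SL_2(\Z)$ of the conjugacy classes of epimorphisms $\varphi\colon F_2\to G$,
see~\cite{Chen18}.

To a representation $F_2\to\SL_2(\Bbbk)$ we assign its \emph{trace triple}
$(x,y,z)=(\tr a,\tr b,\tr ab)$. All other traces are integral polynomials in $x$,
$y$, $z$, and the group $\PSL_2(\Z)$ acts on the triples, preserving
$x^2+y^2+z^2-xyz$. The twists $(a,b)\mapsto(a,ab)$ and $(a,b)\mapsto(ab,b)$ send
$(x,y,z)$ to $(x,z,xz-y)$ and $(z,y,yz-x)$, respectively. After changing the signs
of all three coordinates, the invariant surfaces take the form~\eqref{eq.cubic}
with $\theta_x=\theta_y=\theta_z=0$, and the squares of the two twists become
$s_zs_y$ and $s_zs_x$. These squares freely generate $\Gamma(2)/\!\pm1$; this
identifies the latter group with~$W^+$.

Let $G=\SL_2(\F_q)$ or $\PSL_2(\F_q)$. Consider a component~$C$ of $M(G)_{\CC}$,
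given by an epimorphism~$\varphi$, and let $H\subset\PSL_2(\Z)$ be the image of the
stabilizer. Lift $\varphi$ to $\SL_2(\F_q)$, if necessary, and let $O$ be the
$W^+$-orbit of the trace triple of the lift. As there are at most four lifts, the
$H$-orbit of this triple has at most four elements. Hence, the stabilizer of the
triple in $H\cap W^+$ has index at most~$24$ in~$H$. The corresponding curve
covers both~$C$, with degree at most~$24$, and~$C_O$. By Theorem~\ref{th.cubic},
\begin{equation}\label{eq.compare}
\gon C\ge\tfrac1{24}\gon C_O\ge\tfrac{c}{24}\,|O|^{0.46}.
\end{equation}

\subsection{Small orbits}
We use the following case of~\cite[Theorem A]{BGMW}: an irreducible representation
$F_2\to\SL_2(\CC)$ whose class has a finite $\SL_2(\Z)$-orbit either has finite
image or preserves a pair of lines.

\begin{lemma}\label{lem.small}
For each $n$, there are only finitely many $q$ for which some pair of elements of
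$\SL_2(\F_q)$ projects to a generating pair of $\PSL_2(\F_q)$ and has a trace
triple with a $W^+$-orbit of size at most~$n$.
\end{lemma}

\begin{proof}
Otherwise, take a sequence of such pairs with $q_i\to\infty$. Its ultraproduct is a
pair $(a,b)$ in $\SL_2(\K)$, where $\K=\prod\bar\F_{q_i}/\omega$. The trace triple
$(x,y,z)$ of this pair has an orbit of size at most~$n$.

Let $\K$ have characteristic~$0$. Embed the algebraic closure of the field
generated by the entries of~$a$ and~$b$ into~$\CC$. By the statement quoted above
and the list of finite subgroups of $\SL_2(\CC)$, the group $\langle a,b\rangle$
either has order at most~$120$ or preserves a set of one or two lines. Both
properties are inherited by almost all pairs of the sequence, which is absurd.

Let $\K$ have characteristic $p>0$. If two of $x$, $y$, $z$ vanish, then almost all
groups $\PSL_2(\F_{q_i})$ are generated by two elements of order at most two, which
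is also absurd. Hence, $(y,z)\ne0$. The square of the first twist retains~$x$ and
acts on $(y,z)$ by a linear map of determinant~$1$ and trace $x^2-2$. This map has
a nonzero periodic vector, so its eigenvalues are roots of unity, and $x$ is
algebraic over~$\F_p$. By symmetry, so are~$y$ and~$z$. Then, for almost all~$i$, the
trace triple, and with it all traces, lie in one fixed finite field. On the other
hand, up to sign, each element of $\F_{q_i}$ is a trace. This contradicts
$q_i\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{th.MG} and Corollary~\ref{cor.points}}
The first statement of the theorem follows from~\eqref{eq.compare} and
Lemma~\ref{lem.small}. For the second one, note that each curve $M(G)$ has finitely
many components and that a curve of genus~$g$ has gonality at most $g+1$.

By a theorem of Faltings and Frey~\cite[Proposition 2]{Frey}, a geometrically
connected curve of gonality greater than~$2d$ over a number field~$K$ has finitely
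many points of degree at most~$d$ over~$K$. To obtain the corollary, take $q$ so
large that all components of $M(G)_{\CC}$ have gonality greater than~$2d$, and take
for~$K$ a common field of definition of these components.\qed

\end{document}
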